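\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sps}{\mathsf{s}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{proposition}{\bf Proposition}

\begin{document}

\title{Chaos in mixed $p$-spin models down to zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
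We study two mixed $p$-spin models on the hypercube with arbitrary coefficients, external fields and correlations between their disorders, each at positive or at zero temperature. We prove that the overlap between the systems concentrates exponentially at an explicit constant, unless they coincide up to a global spin flip and, at zero temperature, a positive factor. At zero temperature the result covers all near-maximizers simultaneously. In particular, without external field, a Gibbs sample at any positive temperature is almost orthogonal to every near-ground state of the same Hamiltonian.
\end{abstract}

\section{Introduction and main results.}

A spin glass is called chaotic if an arbitrarily small change of its parameters moves the ground state, or the Gibbs measure, to another region of the configuration space. The prediction goes back to \cite{FH,BM}. For mean field models it says that the overlap between configurations taken from the original and the modified system concentrates at a constant. Chen and Panchenko \cite{CP} studied this question at positive temperature for two mixed $p$-spin models with different coefficients and correlated disorders. Under conditions on the parameters they showed that the overlap, or its absolute value, concentrates around its Gibbs average, and for mixtures with sufficiently many terms they bounded it in terms of the Parisi measures. Here we prove chaos for every pair of distinct models, and we allow one or both temperatures to be zero.

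For $j=1,2$ and $\sigma\in\Sigma_N=\{-1,1\}^N$, let
\begin{equation}
H^j(\sigma)=\sum_{p\geq1}\frac{\beta^j_p}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p\leq N}g^j_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}+\bar h_j\sum_{i\leq N}\sigma_i .
\label{H}
\end{equation}
The pairs $(g^1_{i_1,\ldots,i_p},g^2_{i_1,\ldots,i_p})$ are independent, and each is a Gaussian vector with standard marginals and correlation $t_p\in[-1,1]$. All coefficients are real, $\sum_p2^p(\beta_p^j)^2<\infty$, and each system has $\beta_p^j\neq0$ for some $p\geq2$. We collect the linear terms in the fields $h^j_i=\bar h_j+\beta^j_1g^j_i$, write $h=(h^1,h^2)$ for a copy of $(h^1_i,h^2_i)$, and set
$$
\xi_j(x)=\xi_{jj}(x)=\sum_{p\geq2}(\beta^j_p)^2x^p,\qquad \xi_{12}(x)=\xi_{21}(x)=\sum_{p\geq2}t_p\beta^1_p\beta^2_px^p .
$$
The overlap of $\sigma,\rho\in\Reals^N$ is $R(\sigma,\rho)=\sigma\cdot\rho/N$.

A positive temperature can be absorbed in the coefficients, so we give the systems temperatures $T_1,T_2\in\{0,1\}$, labelled so that $T_1\geq T_2$. We read $1/0$ as $\infty$. If $T_j=1$, the object of interest is the Gibbs measure $G^j\propto\exp H^j$. If $T_j=0$, it is the set of near-ground states
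$$
\mathcal{G}^j_\eta=\bigl\{\sigma\in\Sigma_N: H^j(\sigma)\geq\max H^j-\eta N\bigr\}.
$$
We call the systems \emph{equivalent} if $T_1=T_2$ and there are $\varsigma\in\{-1,1\}$ and $\kappa>0$, with $\kappa=1$ when $T_1=1$, such that almost surely
\begin{equation}
\varsigma h^2=\kappa h^1\quad\mbox{and}\quad\varsigma^p\beta^2_pg^2_{i_1,\ldots,i_p}=\kappa\beta^1_pg^1_{i_1,\ldots,i_p}\ \mbox{ for all }p\geq2 .
\label{equiv}
\end{equation}
In this case $H^2(\varsigma\sigma)=\kappa H^1(\sigma)$, so we are looking at the same system twice.

\smallskip\noindent
\textbf{The limiting overlap.} For a function $V$ on a finite set, let $\LL^0V=\max V$ and $\LL^1V=\log\mathrm{Av}\,e^V$, where $\mathrm{Av}$ is the uniform average. A constraint written under $\LL$ means that $V$ is set to $-\infty$ where the constraint fails. Consider one system and drop the index $j$. Let $\mathcal U$ be the set of nonnegative, nondecreasing, right-continuous, integrable functions $\gamma\leq1/T$ on $[0,1)$. For $\gamma\in\mathcal U$, let $\Phi_\gamma(q,x)$ solve
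\begin{equation}
\partial_q\Phi=-\frac{\xi''(q)}2\bigl(\Phi''+\gamma(q)(\Phi')^2\bigr),
\label{PDE}
\end{equation}
where primes on $\Phi$ are derivatives in $x$, with $\Phi(1,x)=\log\cosh x$ if $T=1$ and $\Phi(1,x)=|x|$ if $T=0$. The Parisi formula (\cite{Tal,Pan14} for $T=1$ and \cite{AC17} for $T=0$) states that
\begin{equation}
\lim_{N\to\infty}\frac1N\e\,\LL^TH=P:=\min_{\gamma\in\mathcal U}\PP(\gamma),\qquad
\PP(\gamma)=\e\Phi_\gamma(0,h)-\frac12\int_0^1\gamma(q)q\xi''(q)\,dq .
\label{Parisi}
\end{equation}
The minimizer is unique, because $\gamma\mapsto\Phi_\gamma(0,x)$ is strictly convex \cite{AC15,CHL}. (Some of these papers omit the term $p=1$, which only adds the average over $h$. The analysis of the functional in \cite{CHL} does not use the parity of $\xi$.)

Denote the minimizers by $\gamma_j$, and let $\Phi_j=\Phi_{\gamma_j}$ and $c_j=\inf\{q:\gamma_j(q)>0\}\wedge1$. If $T_j=1$, then $\gamma_j$ is the distribution function of the Parisi measure and $c_j$ is the bottom of its support. For $|u|\leq\sqrt{c_1c_2}$, let $(z_1,z_2)$ be a centered Gaussian vector, independent of $h$, with variances $\xi_j'(c_j)$ and covariance $\xi_{12}'(u)$, and put
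\begin{equation}
\varphi(u)=\e\,\Phi_1'(c_1,h^1+z_1)\,\Phi_2'(c_2,h^2+z_2).
\label{fixed}
\end{equation}
We set $u_*=0$ if $c_1c_2=0$. Otherwise $u_*$ is the unique fixed point of $\varphi$, see Lemma \ref{LemFix}. Thus $|u_*|\leq\sqrt{c_1c_2}$. Since $\Phi_j'$ is odd, $u_*=0$ whenever $h^1$ or $h^2$ vanishes identically.

\smallskip\noindent
\textbf{Chaos at all temperatures.} Our main result is the following.

\begin{theorem}\label{Main}
Suppose that the systems are not equivalent. For every $\eps>0$ there are $\eta,K>0$ such that the following holds for all $N$.
\begin{enumerate}
\item[(a)] If $T_1=T_2=0$, then
$$\p\bigl(|R(\sigma,\rho)-u_*|\geq\eps\mbox{ for some }\sigma\in\mathcal G^1_\eta,\ \rho\in\mathcal G^2_\eta\bigr)\leq Ke^{-N/K}.$$
\item[(b)] If $T_1=1$ and $T_2=0$, then
$$\e\,G^1\bigl(\sigma:|R(\sigma,\rho)-u_*|\geq\eps\mbox{ for some }\rho\in\mathcal G^2_\eta\bigr)\leq Ke^{-N/K}.$$
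\item[(c)] If $T_1=T_2=1$, then
$$\e\,(G^1\times G^2)\bigl(|R(\sigma,\rho)-u_*|\geq\eps\bigr)\leq Ke^{-N/K}.$$
\end{enumerate}
\end{theorem}
\noindent
Outside the replica symmetric phase the hypothesis is also necessary.

\begin{theorem}\label{Converse}
Suppose that the systems are equivalent, and that either the temperature is zero or the Parisi measure is not a point mass. Then the conclusion of Theorem \ref{Main} fails for every constant in place of $u_*$.
\end{theorem}

\noindent
\textit{Example 1.} Let $H$ be any mixed $p$-spin Hamiltonian without linear terms, for instance that of the Sherrington--Kirkpatrick (SK) model. By (b), however large $\beta$ is, a sample from the Gibbs measure of $\beta H$ is almost orthogonal to all near-ground states of $H$. Keeping a fixed nonzero overlap with such a sample costs an energy of order $N$.

\smallskip\noindent
\textit{Example 2.} In a mixture of $2$-spin and $3$-spin terms without field, keep the disorder and change the ratio of the two positive coefficients by any amount. By (a), the old and the new near-ground states are almost orthogonal. Part (a) also covers changes of the field, and the resampling of a single term of a mixture.

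\smallskip\noindent
\textit{Example 3.} The hypotheses of each of Theorems 1--4 in \cite{CP} exclude equivalence. Hence (c) strengthens their conclusions to exponential concentration at a deterministic value, with no condition on which interactions are present.

\smallskip\noindent
\textbf{Earlier work.} At positive temperature, chaos in disorder was proved for even models in \cite{Chatt,Chen13}, and under convexity assumptions in \cite{Chen17}. Chen \cite{Chen14} introduced the equation $\varphi(u)=u$ for pairs of even models. He proved chaos under conditions like those of \cite{CP}, and also for two random fields with the same law. Chaos in temperature was proved by Panchenko \cite{Pan16} for generic even models. Aronow and Lopatto \cite{AL} proved it for the SK model without field and gave a criterion for other even models. At zero temperature, chaos under a perturbation of the whole disorder was proved in \cite{CHL} for even models and in \cite{Eldan} for general mixtures without field. We know of no published result on the situations of Examples 1 and 2 in this generality. Our proof does not give explicit values of $\eta$ and $K$. It is specific to Ising spins, and it has to be, since pure spherical models are not chaotic in temperature \cite{Subag17}.

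\smallskip\noindent
\textbf{Outline of the proof.} If chaos fails, a common Gaussian field of vanishing strength, placed on one level of a Ruelle cascade, moves the overlap away from $u_*$. The cavity method describes the resulting system by a planar diffusion. We look at the last time at which its two coordinates interact, and show that the existence of such a time forces the systems to be equivalent. At zero temperature we must also prevent the overlap within one system from reaching $1$ at a finite level of the cascade. This is done by a sequence of auxiliary fields on high levels.

Several tools are borrowed. Uniform concentration for many nearly orthogonal replicas is due to Subag \cite{Subag24}, and its combination with Guerra's bound \cite{Guerra} on the cube comes from \cite{CPS,CPS2}. For even models, \cite{AL} also obtains conditional magnetization laws from bounds on several replicas and extracts information from their tails. Cascade fields are used as in Mourrat \cite{Mourrat}, and the cavity computation follows \cite{ASS,CM}. Boursier and Mourrat \cite{BoM} also work along one branch of the cascade and obtain overlap concentration without ultrametricity, by a different argument.

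\section{Trees of replicas in one system.}

In this section we show that trees of typical configurations of one system follow the Parisi diffusion, up to an extensive cost in free energy. Except in Lemma \ref{LemFix}, the index $j$ is dropped.

We use the following standard facts about (\ref{PDE}), see \cite{AC15,JT,AC17,CHL}. For a step function $\gamma$ the solution is given by iterated Cole--Hopf transforms, and it is Lipschitz in $\gamma\in L^1$ for the uniform norm. It is even, convex and $1$-Lipschitz in $x$. Its spatial derivatives are continuous and bounded on $[0,b]\times\Reals$ for $b<1$, and for $b=1$ if $T=1$. Along the diffusion
$$
dX_q=\gamma(q)\xi''(q)\Phi'(q,X_q)\,dq+\sqrt{\xi''(q)}\,dW_q,
$$
the process $\Phi'(q,X_q)$ is a martingale, which ends at $\tanh X_1$ or $\mathrm{sign}\,X_1$. For $X_0=h$, the function $\Gamma(q)=\e\Phi'(q,X_q)^2$ satisfies $\Gamma'(q)=\xi''(q)\e\Phi''(q,X_q)^2$. The derivative of $\PP$ at $\gamma$ toward $\tilde\gamma$ is $\frac12\int\xi''(q)(\Gamma(q)-q)(\tilde\gamma-\gamma)\,dq$. Hence, for the minimizer,
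\begin{equation}
q\mapsto\int_q^1\xi''(r)(\Gamma(r)-r)\,dr\ \mbox{ is minimal at $c$, and is nonnegative if $T=0$.}
\label{opt}
\end{equation}

\begin{lemma}\label{LemPDE}
Let $\gamma\in\mathcal U$ and $0\leq b<1$.
\begin{enumerate}
\item[(i)] We have $\Phi''(b,\cdot)>0$ and $-\log(1-\Phi'(b,x))\sim\omega(x)$ as $x\to\infty$, where
$$
\omega(x)=2x\ \mbox{ if }T=1,\qquad\omega(x)=\frac{x^2}{2(\xi'(1)-\xi'(b))}\ \mbox{ if }T=0 .
$$
If $T=1$, then moreover $\Phi''(b,x)=Ce^{-2x}(1+O(e^{-2x}))$ for some $C>0$.
\item[(ii)] For $a<b$, the density $p(x,\cdot)$ of $X_b$ given $X_a=x$ satisfies
$$
\log p(x,y)=-\frac{(y-x)^2}{2(\xi'(b)-\xi'(a))}+\gamma(b)\Phi(b,y)+\chi(x,y),
$$
where $\chi$ is Lipschitz on $\Reals^2$ and concave in $y$.
\item[(iii)] If $T=0$ and $\gamma$ is the minimizer, then $\e\Phi''(q,X_q)\to0$ as $q\to1$, and $\gamma$ is unbounded.
\end{enumerate}
\end{lemma}
\noindent
\textbf{Proof.} (i) Differentiating (\ref{PDE}) twice, we get for $b<b'<1$ and $X_b=x$ that
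\begin{equation}
\Phi''(b,x)=\e\Bigl[\Phi''(b',X_{b'})\exp\int_b^{b'}\gamma\xi''\Phi''(q,X_q)\,dq\Bigr].
\label{FK}
\end{equation}
This is positive since $X_{b'}$ has a positive density. Let $\mathcal N$ be the Gaussian martingale part of $X-x$ on $[b,1]$, and let $J=\int_b^1\gamma\xi''$. Since $|X_1-x-\mathcal N_1|\leq J$, the martingale property of $\Phi'$ gives the tail estimate. If $T=1$, we can take $b'=1$ in (\ref{FK}), and we find that $1-\Phi'+\Phi''\leq Ce^{-2x}$ uniformly in $q$. Consequently the exponent in (\ref{FK}) and the quantities
$$
X_1-x-\mathcal N_1-J,\qquad\tfrac14e^{2X_1}\cosh^{-2}X_1-1
$$
are bounded and are $O(e^{-2x+2\sup|\mathcal N|})$. Substituting in (\ref{FK}) gives the expansion, with $C=4\e e^{-2(\mathcal N_1+J)}$.

(ii) By the formulas of Girsanov and It\^o, the law of $X$ on $[a,b]$ has the density
\begin{equation}
\exp\Bigl(\gamma(b)\Phi(b,X_b)-\gamma(a)\Phi(a,x)-\int_{(a,b]}\Phi(q,X_q)\,d\gamma(q)\Bigr)
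\label{Girsanov}
\end{equation}
with respect to the driftless process. Given its endpoint $y$, the driftless process is a centered Gaussian bridge plus a linear function of $(x,y)$. Average over the bridge. The Lipschitz property of $\chi$ follows from that of $\Phi$, and its concavity follows from the convexity of $\Phi$ and Pr\'ekopa's theorem.

(iii) If $\Gamma'\geq2$ on some interval $[q,1)$, then $\Gamma(r)\leq1-2(1-r)<r$ there, contrary to (\ref{opt}). So $\e\Phi''(q,X_q)^2$ is bounded along a sequence $q\to1$. The drift of $X$ is nondecreasing in $x$. Therefore, given $h$ and the bridge of the driving martingale on $[0,q]$, the variable $X_q$ is a function of the endpoint of that martingale with derivative at least $1$. Its density is thus at most $(2\pi\xi'(q))^{-1/2}$. Splitting according to whether $|X_q|\leq\eps$, we get along the sequence
$$
\e\Phi''(q,X_q)\leq C\sqrt\eps+C(1-\Phi'(q,\eps)).
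$$
The last term tends to zero, and $\e\Phi''(q,X_q)$ is nonincreasing by (\ref{FK}). This proves the first claim. If $\gamma$ were bounded, (\ref{Girsanov}) and Jensen's inequality would bound the density of $X_q$ from below on $[-1,1]$, uniformly in $q\geq1/2$. Since $\int_{-1}^1\Phi''(q,x)\,dx\to2$, this contradicts the first claim.
\qed

\smallskip\noindent
The next lemma is the fixed point argument of \cite{Chen14}.

\begin{lemma}\label{LemFix}
We have $c_j<1$. If $c_1c_2>0$, then $\varphi$ has exactly one fixed point.
\end{lemma}
\noindent
\textbf{Proof.} The first claim follows from Lemma \ref{LemPDE}(iii) if $T_j=0$, and from (\ref{opt}) and $\Gamma_j(1)<1$ if $T_j=1$. If $c_j>0$, then (\ref{opt}) gives $\Gamma_j(c_j)=c_j$ and $\Gamma_j'(c_j)\leq1$. Hence $\varphi$ maps $[-\sqrt{c_1c_2},\sqrt{c_1c_2}]$ to itself. In the interior of this interval $(z_1,z_2)$ is nondegenerate, $\xi_{12}''(u)^2\leq\xi_1''(c_1)\xi_2''(c_2)$, and
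$$
\varphi'(u)=\xi_{12}''(u)\,\e\,\Phi_1''(c_1,h^1+z_1)\Phi_2''(c_2,h^2+z_2).
$$
The functions $\Phi_j''(c_j,\cdot)$ are not constant, so the Cauchy--Schwarz inequality is strict here and $|\varphi'(u)|<1$.
\qed

\smallskip
For the rest of this section $\gamma$ is the minimizer. Let $\mathcal T_{a,b}F$ be the value at time $a$ of the solution of (\ref{PDE}) that equals $F$ at time $b$, and let
$$
\Theta(a,b)=\frac12\int_a^b\gamma(q)q\xi''(q)\,dq,\qquad\Lambda(q,y)=\inf_x\bigl(\Phi(q,x)-xy\bigr),\quad|y|\leq1 .
$$
We extend $H$ to $[-1,1]^N$ by (\ref{H}) and put $H_m(y)=H(y)-H(m)-\nabla H(m)\cdot(y-m)$.

\begin{lemma}\label{LemBand}
Fix $0\leq a\leq b\leq1$, $\beta\geq1$, $\delta\geq0$ and a finite set $S\subset[-1,1]$, and let $J=\int_a^b\gamma\xi''$. For $m\in[-1,1]^N$ with $|R(m,m)-a|\leq\delta$, let
$$
\mathcal B(m)=\bigl\{y\in S^N:|R(y,y)-b|\leq\delta,\ |R(y,m)-a|\leq\delta\bigr\}.
$$
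For $f_i:S\to\Reals$, let $F_i(x)=\beta^{-1}\log\sum_{y\in S}e^{\beta(xy+f_i(y))}$. Then, uniformly in $m$, $(f_i)$ and $x\in\Reals^N$,
\begin{align}
&\frac1\beta\e\log\sum_{y\in\mathcal B(m)}\exp\beta\Bigl(H_m(y)+(x+Jm)\cdot(y-m)+\sum_if_i(y_i)\Bigr)\nonumber\\
&\quad\leq\sum_i\bigl(\mathcal T_{a,b}F_i(x_i)-x_im_i\bigr)-N\Theta(a,b)+CN\Bigl(\beta\delta+\int_0^1(\gamma-\beta)_+\Bigr)+o(N),
\label{band}
\end{align}
where $C$ depends only on the model.
\end{lemma}
\noindent
\textbf{Proof.} Let $\xi_a(r)=\xi(r)-\xi(a)-\xi'(a)(r-a)$. The quantity $N^{-1}\e H_m(y)H_m(y')$ is a smooth function of the overlaps of $y,y',m$, and it equals $\xi_a(R(y,y'))$ when the three overlaps involving $m$ equal $a$. On $\mathcal B(m)$ it is therefore $\xi_a(R(y,y'))+O(\delta)$.

Approximate $\gamma\wedge\beta$ in $L^1[a,b]$ by a step function. Take a Ruelle cascade $(v_\alpha)$ whose parameters are its values divided by $\beta$, with the corresponding overlaps $q=q_{\alpha\wedge\alpha'}\in[a,b]$, where $q=b$ for $\alpha=\alpha'$. Let $Z_i(\alpha)$ and $Y(\alpha)$ be independent Gaussian fields with covariances $\xi_a'(q)$ and $N((q-a)\xi_a'(q)-\xi_a(q))$. On the left side of (\ref{band}), sum also over $\alpha$ with weights $v_\alpha$, and replace $H_m(y)$ by
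$$
\sqrt t\,(H_m(y)+Y(\alpha))+\sqrt{1-t}\,Z(\alpha)\cdot(y-m).
$$
By Gaussian integration by parts, the derivative in $t$ is
$$
-\frac{\beta N}2\e\bigl\la\xi(R)-\xi(q)-\xi'(q)(R-q)\bigr\ra+O(\beta\delta N),\qquad R=R(y,y').
$$
We use Talagrand's positivity principle in the form of \cite{Pan07}. For each $\eps>0$, there is a mixture of centered Gaussian processes on the unit sphere, with variances bounded in terms of $\eps$ only, with the following property. After any probability measure on the sphere is tilted by this process, two samples have scalar product below $-\eps$ with probability at most $\eps$. Add this process, evaluated at $(y-m)/|y-m|$ (at any fixed unit vector if $y=m$), to the exponent. The free energy changes by $O_\eps(1)$, and now $R\geq-4\eps-3\delta$ with probability at least $1-\eps$. Since $\xi$ is convex on $[0,1]$, the derivative is at most $C\beta(\eps+\delta)N$.

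At $t=1$ the field $Y$ contributes $\frac N2\int_a^b(\gamma\wedge\beta)(q-a)\xi''\,dq$. At $t=0$ we enlarge $\mathcal B(m)$ to $S^N$, and the sites decouple. Replace $\gamma\wedge\beta$ by $\gamma$ in both terms, at a cost $CN\int(\gamma-\beta)_+$. Site $i$ then contributes
$$
\mathcal T_{a,b}\bigl[z\mapsto F_i(z)-m_iz\bigr](x_i+Jm_i)=\mathcal T_{a,b}F_i(x_i)-x_im_i-\tfrac12Jm_i^2 ,
$$
as one checks by substitution in (\ref{PDE}). Since $\sum_im_i^2=N(a+O(\delta))$ and $\eps$ is arbitrary, (\ref{band}) follows.
\qed

\smallskip
Fix $0\leq a<b<1$. Let $\K=\K_{a,b}$ be the transition kernel of the martingale $\Phi'(q,X_q)$,
$$
\K\psi(y)=\e\bigl[\psi(\Phi'(b,X_b))\,\big|\,\Phi'(a,X_a)=y\bigr],\qquad\K\psi(\pm1)=\psi(\pm1).
$$
It preserves $C[-1,1]$. We call $(\sigma^{\ell,\ell'})_{\ell,\ell'\leq d}\in\Sigma_N^{d^2}$ a \emph{tree} if the overlap of any two members with different indices is within $1/d$ of $b$ when their first indices agree, and within $1/d$ of $a$ otherwise. For a Lipschitz function $\psi$, let
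\begin{equation}
y^\ell=\frac1d\sum_{\ell'}\sigma^{\ell,\ell'},\qquad\bar y=\frac1d\sum_\ell y^\ell,\qquad
D=\frac1N\sum_{i\leq N}\Bigl|\frac1d\sum_\ell\psi(y^\ell_i)-\K\psi(\bar y_i)\Bigr| .
\label{defD}
\end{equation}

\begin{proposition}\label{PropTree}
For every $\eps>0$ there is $\eta>0$ such that, for each large $d$, with probability tending to one as $N\to\infty$,
$$
\LL^T_{\{\mathrm{trees\ with\ }D\geq\eps\}}\sum_{\ell,\ell'}H(\sigma^{\ell,\ell'})\leq d^2N(P-\eta).
$$
\end{proposition}
\noindent
\textbf{Proof.} Take $\delta=2/d$, and let $S$ be the grid of $d^2+1$ equally spaced points from $-1$ to $1$. We write $o_d$ for constants that vanish as $d\to\infty$. Call $d$ points of $\mathcal B(m)$ an \emph{$(a,b)$-family over $m$} if their mean is exactly $m$ and their mutual overlaps are within $\delta$ of $a$. In a tree, $(y^\ell)$ is an $(a,b)$-family over $\bar y$, and $(\sigma^{\ell,\ell'})_{\ell'}$ is a $(b,1)$-family over $y^\ell$. For fixed $m$ and $(f_i)$, consider
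$$
V=\frac1{\beta d}\log\sum_{\mathrm{families\ over\ }m}\exp\beta\sum_\ell\Bigl(H(y^\ell)-H(m)+\sum_if_i(y^\ell_i)\Bigr).
$$
Linear functions of $y^\ell-m$ sum to zero over a family. Hence $\e V$ is at most the right side of (\ref{band}), for every $x$. The variance of $\sum_\ell(H(y^\ell)-H(m))$ is at most $CN(d+d^2\delta)\leq CNd$. By Gaussian concentration, $V\leq\e V+Nd^{-1/4}$ outside an event of probability $e^{-N\sqrt d/C}$. For large $d$, this holds simultaneously for all $m\in S^N$ and for any $2^N$ prescribed choices of $(f_i)$. With $\beta=\sqrt d$, the errors in (\ref{band}) and the quantity $\beta^{-1}\log|S^N|$ are $No_d$. We obtain three estimates, each valid for all trees with probability tending to one.

First, take $(b,1)$-families in $\Sigma_N$. Use $\beta=1$, $f_i=-\log2$ if $T=1$, and $\beta=\sqrt d$, $f_i=0$ if $T=0$. Optimizing over $x$ gives
\begin{equation}
\frac1d\,\LL^T_{\{\mathrm{families\ over\ }y^\ell\}}\sum_{\ell'}H(\sigma^{\ell,\ell'})\leq H(y^\ell)+\sum_i\Lambda(b,y^\ell_i)-N\Theta(b,1)+No_d .
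\label{st2}
\end{equation}

Second, take $(a,b)$-families, $\beta=\sqrt d$ and $f_i=\Lambda(b,\cdot)+t\varsigma_i\psi$, where $t>0$ and $\varsigma_i=\pm1$. Since $\Phi''(b,\cdot)$ is bounded, $xy+\Lambda(b,y)\leq\Phi(b,x)-(y-\Phi'(b,x))^2/C$. Therefore
$$
F_i(x)\leq\Phi(b,x)+t\varsigma_i\psi(\Phi'(b,x))+Ct^2+o_d .
$$
The difference of two solutions of (\ref{PDE}) obeys the Cole--Hopf recursion under the law of the diffusion associated with one of them. So Jensen's inequality gives, for bounded $g$ and $\bar\gamma=1+\gamma(b)$,
$$
\mathcal T_{a,b}(\Phi(b,\cdot)+g)(x)-\Phi(a,x)\leq\frac1{\bar\gamma}\log\e_xe^{\bar\gamma g(X_b)}\leq\e_xg(X_b)+\bar\gamma\|g\|_\infty^2,
$$
where $\e_x$ refers to $X_a=x$. Choose $x_i$ with $\Phi'(a,x_i)=m_i$, letting $x_i\to\pm\infty$ if $m_i=\pm1$. Site $i$ then contributes at most $\Lambda(a,m_i)+t\varsigma_i\K\psi(m_i)+Ct^2+o_d$ to (\ref{band}). Maximizing over the signs, we get
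\begin{equation}
\frac1d\sum_\ell\Bigl(H(y^\ell)+\sum_i\Lambda(b,y^\ell_i)\Bigr)\leq H(\bar y)+\sum_i\Lambda(a,\bar y_i)-N\bigl(\Theta(a,b)+tD-Ct^2-o_d\bigr).
\label{st1}
\end{equation}

Third, apply Lemma \ref{LemBand} on $[0,a]$ with $m=0$, $x=(h_i)$, $\beta=\sqrt d$ and $f_i=\Lambda(a,\cdot)$. By Gaussian concentration,
\begin{equation}
H(\bar y)+\sum_i\Lambda(a,\bar y_i)\leq N\bigl(\e\Phi(0,h)-\Theta(0,a)+o_d\bigr).
\label{st0}
\end{equation}
There are at most $(d+1)^{dN}=\exp(d^2No_d)$ choices of $(y^\ell)$. Combining (\ref{st2})--(\ref{st0}) gives the bound $d^2N(P-t\eps+Ct^2+o_d)$, and it remains to choose $t$ small.
\qed

\section{Cavity equations for coupled systems.}

We now couple the systems through a cascade. Fix a rational $\zeta_*\in(0,1/T_1)$ and a vector $w_*=(\varkappa,1/\varkappa)$ with $\varkappa>0$. Let $B=1$ if $T_2=1$, and let $B>\zeta_*$ be an integer otherwise. Put $B_j=1$ if $T_j=1$ and $B_j=B$ if $T_j=0$. Take an integer $k\geq B$ for which $L=k\zeta_*$ is an integer, and let $\zeta_l=l/k$ for $0\leq l\leq Bk$. Level $l\geq1$ carries the following independent \emph{marks}:
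\begin{itemize}
\item a standard Gaussian vector $z_{l,w}\in\Reals^N$, for the basis vector $w=e_j$ of $\Reals^2$ if $\zeta_l<B_j$, and for $w=w_*$ if $l\leq L$;
\item a uniform configuration $s^j\in\Sigma_N$, if $\zeta_l=B_j$.
\end{itemize}
We write $s=(s^1,s^2)=(\sigma,\rho)$, $s^w=w_1\sigma+w_2\rho$ and $U=R(\sigma,\rho)$. Given variances $\tau=(\tau_{l,w})$, define
\begin{equation}
\Psi_{Bk}=\HH=H^1(\sigma)+H^2(\rho)+\sum_{l,w}\sqrt{\tau_{l,w}}\,z_{l,w}\cdot s^w,\qquad
\Psi_{l-1}=\frac1{\zeta_l}\log\e_le^{\zeta_l\Psi_l},
\label{rec}
\end{equation}
where $\e_l$ integrates the marks of level $l$. Let $F_N=\e\Psi_0$.

From now on the marks are tilted, given the disorder, by the density
\begin{equation}
\exp\sum_{l\geq1}\zeta_l(\Psi_l-\Psi_{l-1})=\exp\frac1k\sum_{l\geq0}(\HH-\Psi_l).
\label{path}
\end{equation}
Let $\F_l$ be generated by the disorder and the marks up to level $l$, and let $m_l=\e[s|\F_l]$. Let $Q_l$ be the matrix with entries $Q_l^{jj'}=R(m_l^j,m_l^{j'})$, and put $Q(\zeta)=\e Q_{\lfloor k\zeta\rfloor\wedge Bk}$ for $0\leq\zeta\leq\infty$. This path is nondecreasing in the positive semidefinite order. For $l\geq L$ the recursion splits into a sum, so the two systems are independent given $\F_l$. In particular, $Q^{12}(\zeta)=\e U$ for $\zeta\geq\zeta_*$.

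The gradient of $\Psi_{l'}$ in $z_{l,w}$ is $\sqrt{\tau_{l,w}}\,m^w_{l'}$ for $l'\geq l$. Hence, for a vector field $f$, integration by parts in $z=z_{l,w}$ gives
\begin{equation}
\e f\cdot z=\e\,\mathrm{div}_zf+\sqrt{\tau_{l,w}}\;\e f\cdot\Bigl(\zeta_ls^w+\frac1k\sum_{l'\geq l}(s^w-m^w_{l'})\Bigr).
\label{IBP}
\end{equation}
With $f=s^w$ we obtain
\begin{equation}
\frac1N\frac{\partial F_N}{\partial\tau_{l,w}}=\frac12w^{\top}\Bigl(\zeta_lQ(\infty)+\int_{\zeta_l}^\infty(Q(\infty)-Q(\zeta))\,d\zeta\Bigr)w .
\label{deriv}
\end{equation}

To define replicas, attach independent marks to the vertices of a Ruelle cascade $(v_\alpha)$ with parameters $l/(Bk+1)$, $1\leq l\leq Bk$. Let $\bar B=B+1/k$, and let $\la\cdot\ra$ denote the average over leaves sampled with weights proportional to $v_\alpha e^{\bar B\HH(\alpha)}$. We use the following standard properties \cite[Chapters 2 and 4]{Book}. First, $F_N=\bar B^{-1}\e\log\sum_\alpha v_\alpha e^{\bar B\HH(\alpha)}$. Second, under $\e\la\cdot\ra$ the branching times $\zeta_{a,a'}=(\alpha_a\wedge\alpha_{a'})/k$ have the same law as without the reweighting. In particular, they are uniform on $\{\zeta_0,\ldots,\zeta_{Bk}\}$ and satisfy the Ghirlanda--Guerra identities. Third, given these times, the marks along each sampled branch have the law (\ref{path}), and two branches continue independently after they separate. We write $\sR_{1,2}=(R(s_1^j,s_2^{j'}))_{j,j'}$ for the overlap matrix of two replicas, and
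$$
\Delta=\Var U+\e\bigl\la\|\sR_{1,2}-Q(\zeta_{1,2})\|^2\bigr\ra .
$$

\begin{lemma}\label{LemConc}
Let the $\tau_{l,w}$ be independent and uniform on fixed nondegenerate compact intervals in $(0,\infty)$. Then $\limsup_N\e_\tau\Delta\leq Ck^{-1/2}$, where $C$ depends only on $w_*$. Moreover, there is $C_0$, depending only on $\xi_1$ and $\xi_2$, such that for large $N$ and all $\tau$ in this box,
\begin{equation}
\int_{\zeta_*}^\infty(1-Q^{jj}(\zeta))\,d\zeta\leq C_0,\qquad j=1,2 .
\label{apriori}
\end{equation}
\end{lemma}
\noindent
\textbf{Proof.} Let $\delta_l=N^{-1}\e|m_l-m_{l-1}|^2$, so that $\sum_l\delta_l\leq2$.

\emph{Step 1.} We begin with an estimate in the spirit of stochastic localization \cite{EldanSL}. Let $C^j_l$ be the covariance matrix of $s^j$ given $\F_l$. It vanishes for $\zeta_l\geq B_j$. For $0<\zeta_l<B_j$, let $v$ be a top unit eigenvector of $C^j_{l-1}$, and abbreviate $z=z_{l,e_j}$ and $\tau=\tau_{l,e_j}$. Equation (\ref{IBP}) with $f=(v\cdot z)v$ gives $(\e(v\cdot z)^2)^{1/2}\leq1+\zeta_l\sqrt{\tau N}$. With $f=(v\cdot(s^j-m^j_{l-1}))v$, all the terms on its right side are nonnegative, so
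$$
\sqrt\tau\,\zeta_l\,\e\|C^j_{l-1}\|\leq\e\bigl(v\cdot(m^j_l-m^j_{l-1})\bigr)(v\cdot z)\leq\sqrt{N\delta_l}\,\bigl(1+\zeta_l\sqrt{\tau N}\bigr).
$$
Thus $\e\|C^j_{l-1}\|\leq2N\sqrt{\delta_l}$ for large $N$. For two replicas that separate at level $l$, the conditional mean of $\|\sR_{1,2}-Q_l\|^2$ given $\F_l$ is at most $C(\|C^1_l\|+\|C^2_l\|)/N$. Therefore
\begin{equation}
\frac1k\sum_l\e\bigl[\|\sR_{1,2}-Q_l\|^2\,\big|\,\zeta_{1,2}=\zeta_l\bigr]\leq C\sqrt{B/k}.
\label{thermal}
\end{equation}

\emph{Step 2.} Let $E=z_{l,w}\cdot s^w/N$. As a function of $\sqrt{\tau_{l,w}}$, the quantity $\Psi_0$ has derivative $N\e[E|\F_0]$, and its second derivative is at least $k^{-1}N^2\Var(E|\F_0)$. Also $\e E$ is bounded, by (\ref{IBP}), and $\Var\Psi_0\leq CN$, by the Gaussian Poincar\'e inequality. Integrating the second derivative, and comparing the derivatives of the convex functions $\Psi_0/N$ and $F_N/N$, we get $\e_\tau\e|E-\e E|\to0$. Together with (\ref{IBP}), this shows that
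\begin{equation}
\e_\tau\Bigl|\Cov\Bigl(f,\ B\,R(s^w,s^w)-\frac1k\sum_{l\leq l'<Bk}R(s^w,m^w_{l'})\Bigr)\Bigr|\to0
\label{GG}
\end{equation}
for uniformly bounded $f$ that are measurable with respect to $\F_{l-1}$ and $s$. If $w$ occurs at levels $l$ and $l+1$, subtract the two versions of (\ref{GG}) with $f=w^\top Q_{l-1}w$. We find that $\Cov(f,w^\top Q_lw)\to0$. Since $\e[w^\top Q_lw|\F_{l-1}]-f$ is nonnegative with mean at most $C\delta_l$, it follows that $\e_\tau\Var f\leq C\delta_l+o(1)$. Apart from a bounded number of levels, this controls the diagonal entries of $Q_l$ wherever they are not identically $1$, and the entry $Q^{12}_l$ for $l<L$.

\emph{Step 3.} The remaining entries are handled by a variant of the identities of \cite{CP}. Take $l=L$ and $f=U$ in (\ref{GG}), and combine $w=w_*,e_1,e_2$ to isolate the off-diagonal part. On average over $\tau$,
$$
B\Var U-\frac1{2k}\sum_{L\leq l'<Bk}\Cov\bigl(U,R(\sigma,m^2_{l'})+R(m^1_{l'},\rho)\bigr)\to0 .
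$$
By conditional independence, $R(\sigma,m^2_{l'})=\e[U|\F_{l'},\sigma]$, so its covariance with $U$ is at most $\Var U$. The same holds for $R(m^1_{l'},\rho)$. The left side is therefore at least $\zeta_*\Var U$, and $\e_\tau\Var U\to0$. Since $Q_l^{12}=\e[U|\F_l]$ for $l\geq L$, the bound on $\Delta$ follows.

\emph{Step 4.} Let $H^\circ(s)$ be the sum of the terms with $p\geq2$ in $H^1(\sigma)+H^2(\rho)$. Integration by parts in the disorder, using (\ref{path}), gives
$$
\frac1N\e H^\circ(s)=\frac1k\sum_l\e\Bigl[\xi_1(1)+\xi_2(1)+2\xi_{12}(U)-\sum_{j,j'}\xi_{jj'}(\sR^{jj'}_{1,2})\,\Big|\,\zeta_{1,2}=\zeta_l\Bigr].
$$
Each summand is nonnegative, because it is a multiple of the mean squared distance between $s_1$ and $s_2$ in the canonical metric of $H^\circ$. For $l\geq L$ the cross terms cancel, and $\xi_j(1)-\xi_j(x)\geq\xi_j(1)(1-x^2)$. The left side is at most $N^{-1}\e\max H^\circ\leq C$. Now (\ref{thermal}) and $(Q^{jj}_l)^2\leq Q^{jj}_l$ give (\ref{apriori}).
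\qed

\smallskip
Let $\Xi'(Q)=(\xi'_{jj'}(Q^{jj'}))_{j,j'}$ and $\theta(Q)=\sum_{j,j'}(Q^{jj'}\xi'_{jj'}(Q^{jj'})-\xi_{jj'}(Q^{jj'}))$. By the Schur product theorem, both are nondecreasing on positive semidefinite matrices. Put
$$
A(\zeta)=\Xi'(Q(\zeta))+\sum_{l,w:\ \zeta_l\leq\zeta}\tau_{l,w}ww^\top .
$$
The \emph{one-site model} is defined by the recursion (\ref{rec}) with $\HH=\sps\cdot(h+Z)$. Here $\sps^j$ is a uniform sign attached to level $B_jk$. The vector $Z\in\Reals^2$ is a sum of independent centered Gaussian vectors attached to the levels $0,\ldots,Bk$, whose partial sums have covariances $A(\zeta_l)$. Let $F^\circ$ be the value of $\e\Psi_0$ in this model. Finally, let $\epsilon_d$ be the sum of the following three errors:
\begin{itemize}
\item $\e\la\|\sR_{1,2}-Q(\zeta_{1,2})\|\ra$ in the system with $N+1$ sites, where $Q$ is still the path of the system with $N$ sites;
\item the total variation distance between the joint law of the branching times and the last-site spins of $d$ replicas in that system, and the corresponding law in the one-site model;
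\item $\bigl|F_{N+1}-F_N-F^\circ+\frac12\int_0^\infty(\theta(Q(\infty))-\theta(Q(\zeta)))\,d\zeta\bigr|$.
\end{itemize}

\begin{lemma}\label{LemCav}
For fixed $B$ and $d$, we have $\epsilon_d\to0$ as $\Delta\to0$ and $N\to\infty$, uniformly in $k$ and in $\tau$ with $\sum\tau_{l,w}\leq1$. Moreover $F_{N+1}-F_N\geq-C$, with $C$ independent of $B,k,\tau$ and $N$.
\end{lemma}
\noindent
\textbf{Proof.} Let $\HH'$ be the Hamiltonian on $N$ sites with $N^{(p-1)/2}$ replaced by $(N+1)^{(p-1)/2}$. In law, the Hamiltonian on $N$ sites is $\HH'+y(s)$, where $y$ is an independent Gaussian process with covariance $\theta(\sR_{1,2})+O(1/N)$. The Hamiltonian on $N+1$ sites is the sum of $\HH'$, the external and cascade fields acting on the last spins $\sps$, and an independent Gaussian process $\tilde y(s,\sps)$ with covariance $\sps_1^\top\Xi'(\sR_{1,2})\sps_2+O(1/N)$.

Suppose that $\la\cdot\ra_V$ is obtained from the Gibbs average $\la\cdot\ra'$ of $\HH'$ by adding an independent Gaussian process $V$ with bounded mean and variance. By Jensen's inequality, the density and its inverse have bounded moments. So, for a function $0\leq f\leq1$ of two replicas,
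$$
\e\la f\ra_V\leq C_B(\e\la f\ra')^{1/2},\qquad\e\la f\ra'\leq C_B(\e\la f\ra_V)^{1/2}.
$$
Hence $\sR_{1,2}-Q(\zeta_{1,2})$ and $U-Q^{12}(\infty)$ tend to zero in probability under all these measures. This bounds the first error.

Now interpolate between $\tilde y$ and $\sps\cdot\tilde Z(\alpha)$, and between $y$ and $Y(\alpha)$, where $\tilde Z$ and $Y$ are Gaussian fields on the cascade with covariances $\Xi'(Q(\zeta_{1,2}))$ and $\theta(Q(\zeta_{1,2}))$. By integration by parts, the derivatives of the free energies, and of averages of functions of $d$ replicas bounded by $1$, are at most $C_{B,d}$ times the mean absolute difference of the covariances and of the variances. These tend to zero. After the replacement, the added terms depend on marks independent of those in $\HH'$, so the recursion splits into a sum. For $N+1$ sites the added part is the one-site model. For $N$ sites it contributes $\frac12\sum_l\zeta_l(\theta(Q(\zeta_l))-\theta(Q(\zeta_{l-1})))$, which is the integral in the third error.

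For the last claim, let $F_N'$ be the value of $\e\Psi_0$ for $\HH'$. Jensen's inequality gives $F_{N+1}\geq F_N'$. Building $\HH$ and $\HH'$ from the same disorder gives $F_N-F_N'\leq\e\max|\HH-\HH'|\leq C$.
\qed

\smallskip
We pass to the limit along sequences $(B,k,\tau,N)$ indexed by $n$, adding the index to $Q$ and $A$. Call a sequence \emph{admissible} if
\begin{enumerate}
\item[(A1)] $k,N\to\infty$, $B\to\infty$ when $T_2=0$, and $\sum_{l,w}(\sqrt{\tau_{l,w}}+\zeta_l\tau_{l,w})\to0$;
\item[(A2)] $B^d\epsilon_d\to0$ for every $d$;
\item[(A3)] $\lim_{\zeta\to\infty}\limsup_n\int_\zeta^\infty(1-Q_n^{jj})=0$ for $j=1,2$.
\end{enumerate}
Along a subsequence, $\e U\to u$ and $Q_n$ converges almost everywhere to a right-continuous nondecreasing path $Q$. It satisfies $Q^{12}(\zeta)=u$ for $\zeta\geq\zeta_*$, and $Q^{jj}(\infty)=1$. Let $A=\Xi'(Q)$ and $\tilde\gamma_j(q)=\mathrm{Leb}\{\zeta:Q^{jj}(\zeta)\leq q\}$. By (A3), $\tilde\gamma_j$ belongs to the class $\mathcal U$ of system $j$.

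It is convenient to use the trace as time. Let $r(\zeta)=\tr A(\zeta)$ and $\nu(r)=\mathrm{Leb}\{\zeta:r(\zeta)\leq r\}$. Define a Lipschitz path $\sA$ by $\sA(0)=0$ and $\sA(r(\zeta))=A(\zeta)$, interpolating linearly across the gaps. Consider
\begin{equation}
\partial_r\Phi=-\frac12\Bigl(\tr(\dot\sA\nabla^2\Phi)+\nu\,\nabla\Phi^\top\dot\sA\nabla\Phi\Bigr),\qquad
dX_r=\nu\dot\sA\nabla\Phi(r,X_r)\,dr+\dot\sA^{1/2}dW_r,
\label{PDE2}
\end{equation}
with $X_0=h$, and put $M_r=\nabla\Phi(r,X_r)$. For $r\geq r(\zeta_*)$ the entry $\sA^{12}$ is constant, and there we take
\begin{equation}
\Phi(r,x)=\Phi_{\tilde\gamma_1}(q_1,x_1)+\Phi_{\tilde\gamma_2}(q_2,x_2),\qquad\xi_j'(q_j)=\sA^{jj}(r).
\label{split}
\end{equation}
The same construction applied to $A_n$, with terminal condition $\sum_jB_j^{-1}\log\cosh(B_jx_j)$, gives $\Phi^n$ and $X^n$. By the Cole--Hopf transform, these describe the one-site model exactly: the tilted partial sums of $h+Z$ are the values of $X^n$ at the times $r_n(\zeta_l)$, and $\partial_j\Phi^n$ is the conditional mean of $\sps^j$ when $\zeta_l<B_j$.

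\begin{proposition}\label{PropLim}
Every such limit of an admissible sequence has the following properties.
\begin{enumerate}
\item[(a)] $Q^{jj}(\zeta)<1$ for $\zeta<1/T_j$. For $\zeta<1/T_1$, the spatial derivatives of $\Phi$ are bounded and continuous on $[0,r(\zeta)]\times\Reals^2$, and $Q(\zeta)=\e M_{r(\zeta)}M_{r(\zeta)}^\top$.
\item[(b)] Let $0<\zeta\leq\zeta'<1/T_j$, and let $(r,a)$ be the value of $(r(\cdot),Q^{jj}(\cdot))$ at $\zeta$ or at $\zeta-$. Let $(r',b)$ be its value at $\zeta'$, and suppose that $a<b$. Then the law of $M^j_{r'}$ given $X_r$ is $\K_{a,b}(M^j_r,\cdot)$, where $\K_{a,b}$ is the kernel of system $j$ defined by the minimizer $\gamma_j$.
\item[(c)] $F_{N+1}-F_N\to\e\Phi(0,h)-\frac12\int_0^\infty(\theta(Q(\infty))-\theta(Q(\zeta)))\,d\zeta$.
\end{enumerate}
\end{proposition}
\noindent
\textbf{Proof.} \emph{Step 1: the overlap does not reach $1$.} Suppose that $T_j=0$ and $Q^{jj}(\zeta)=1$ for some integer $\zeta>\zeta_*$. By (A3), $\int_\zeta^\infty(1-Q_n^{jj})\to0$. Let $V_l$ be the expected conditional variance of $\sps^j$ at level $l$ in the one-site model. It is nonincreasing in $l$. By symmetry between sites and (A2), $k^{-1}\sum_{l\geq k\zeta}V_l\to0$. Let $\zeta_l=\zeta+1$ and $r=r_n(\zeta_l)$. Differentiating the recursion twice gives
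\begin{equation}
\e\,\partial_j^2\Phi^n(r,X^n_r)=\sum_{l'>l}\zeta_{l'}(V_{l'-1}-V_{l'})=\zeta_lV_l+\frac1k\sum_{l'\geq l}V_{l'}\to0 .
\label{susc}
\end{equation}
On the other hand, $\int\nu_n\,dr$ is bounded by (A1) and (A3), so $|\Phi^n(\cdot,x)-|x_1|-|x_2||\leq C$. The function $\partial_j^2\Phi^n(r,\cdot)$ depends only on $x_j$, and by convexity its integral over some fixed compact interval is at least $1$. Up to time $r$ the parameter is at most $\zeta+1$, and $A_n^{jj}(\zeta_l)\to\xi_j'(1)>0$. By the planar version of (\ref{Girsanov}) and Jensen's inequality, the density of the $j$th coordinate of $X^n_r$ is bounded below on that interval, uniformly in $n$. This contradicts (\ref{susc}).

\emph{Step 2: convergence.} Above level $L$, the function $\Phi^n$ is a sum of two one-dimensional solutions. Their terminal conditions converge uniformly, and their parameters converge in $L^1$ by (A1) and (A3). So they converge to those in (\ref{split}). Fix a finite $\zeta>\zeta_*$. If $T_j=1$, the terminal condition is smooth. If $T_j=0$, then by Step 1 there is a finite $\zeta'$ with $Q^{jj}(\zeta')>Q^{jj}(\zeta)$, so the equation runs for a positive variance with a bounded parameter before it reaches $r_n(\zeta)$. In both cases Duhamel's formula bounds all spatial derivatives of $\Phi^n(r_n(\zeta),\cdot)$ uniformly in $n$.

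These bounds persist on $[0,r_n(\zeta)]$. Indeed, the Hessian is the conditional expectation of its final value plus $\int\nu_n\,d\la M^n\ra$, where $M^n=\nabla\Phi^n(\cdot,X^n)$ is a bounded martingale. The higher derivatives solve linear equations with bounded coefficients. Now round $\nu_n$ and $\nu$ to a fixed fine grid of continuity points of $Q$. This changes the solutions, their gradients and the diffusions by a uniformly small amount. It leaves finitely many Cole--Hopf steps, whose covariances converge. It follows that (\ref{PDE2}) has a solution with the stated regularity, that $F^\circ\to\e\Phi(0,h)$, and that the laws of $(X^n,M^n)$ at finitely many continuity points $\zeta$ converge, also for branching copies.

Part (c) follows from this, (A2) and (A3). By symmetry between sites, $\sR_{1,2}$ and $\sps_1\sps_2^\top$ have the same mean on $\{\zeta_{1,2}\in I\}$ for any interval $I$. For bounded $I\subset[0,1/T_1)$ we get $\int_IQ=\int_I\e M_{r(\zeta)}M_{r(\zeta)}^\top d\zeta$ in the limit. By right-continuity and $|M^j|<1$, this completes (a).

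\emph{Step 3: proof of (b).} Fix a Lipschitz $\psi$, a number $\eps>0$ and a large $d$. Choose a short closed interval $I$ just to the right or just to the left of $\zeta$, according to the definition of $r$, and a short closed interval $I'$ just to the right of $\zeta'$. We take them so close to these points that, for large $n$, $Q_n^{jj}$ is within $1/(2d)$ of $a$ on $I$ and of $b$ on $I'$. Sample $d^2$ replicas, indexed by $(\ell,\ell')$, from the system with $N+1$ sites. Let $E$ be the event that two replicas separate at a time in $I'$ when their first indices agree, and at a time in $I$ otherwise.

We have $\p(E)\geq(c/B)^{d^2}$ for some $c=c(d,I,I')>0$ and all large $n$. To see this, add the replicas one at a time. Require $(\ell,1)$ to separate from $(1,1)$ at a new time in $I$, and $(\ell,\ell')$ to separate from $(\ell,1)$ at a new time in $I'$. By the Ghirlanda--Guerra identities each step has conditional probability at least $c/B$, and ultrametricity determines the other times. Thus, by (A2), the errors of Lemma \ref{LemCav} vanish also after conditioning on $E$. In particular, the configurations of system $j$ form a tree with conditional probability tending to one.

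Given the branching times, each branch has the law (\ref{path}). Equation (\ref{IBP}) with $f=z_{l,w}$ gives $\e|z_{l,w}|\leq C\sqrt N(1+\zeta_l\sqrt{\tau_{l,w}})$. By (A1), the total cascade field $y$ acting on $s^j$ therefore satisfies $\max_\sigma|y\cdot\sigma|=o(N)$ in probability. On $E$, given these fields, the $d^2$ configurations are independent, with laws proportional to $\exp B_j(H^j(\sigma)+y\cdot\sigma)$. If $T_j=1$, their joint law is at most $e^{o(N)}(G^j)^{\otimes d^2}$. If $T_j=0$, then $B_j\to\infty$ and their energies are within $o(N)$ of the maximum, in probability. In both cases Proposition \ref{PropTree}, (\ref{Parisi}) and Gaussian concentration give $\limsup_n\e[D\,|\,E]\leq\eps$.

By symmetry, we may replace $D$ by the term of (\ref{defD}) that belongs to the last site, and then pass to the one-site model. Let $n\to\infty$, shrink $I$ and $I'$ to $\zeta$ and $\zeta'$, and finally let $d\to\infty$. The law of large numbers yields
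$$
\e\bigl|\e[\psi(M^j_{r'})\,|\,X_r]-\K_{a,b}\psi(M^j_r)\bigr|\leq\eps .
$$
Since $\eps$ and $\psi$ are arbitrary, (b) follows.
\qed

\section{Decoupling of the limiting equations.}

Fix a limit as in Proposition \ref{PropLim}, and let $\mathcal S$ be the closure of $\{r(\zeta):0\leq\zeta\leq\zeta_*\}$. Put $\sQ(r)=\e M_rM_r^\top$. By Proposition \ref{PropLim}(a) and It\^o's formula,
\begin{equation}
\sA=\Xi'(\sQ)\ \mbox{ on }\mathcal S,\qquad\dot\sQ=\e\bigl[\nabla^2\Phi\,\dot\sA\,\nabla^2\Phi\bigr].
\label{self}
\end{equation}
In the next three lemmas we assume that $\sA^{12}$ is \emph{not} constant on $[r(0),r(\zeta_*)]$. Let $r_*>r(0)$ be the smallest time after which it is constant. Since $\sA$ is affine on the gaps of $\mathcal S$, we have $r_*\in\mathcal S$. Formula (\ref{split}) holds for all $r\geq r_*$, and we write
$$
\Phi(r_*,x)=\phi_1(x_1)+\phi_2(x_2),\qquad\phi_j=\Phi_{\tilde\gamma_j}(q_j,\cdot),\qquad q_j=\sQ^{jj}(r_*)<1 .
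$$
Let $\omega_j$ be the function in Lemma \ref{LemPDE}(i) for system $j$ at time $q_j$. We will show that, for some constant $C_*>0$,
\begin{equation}
\phi_1''(X^1_{r_*})=C_*\phi_2''(X^2_{r_*})\quad\mbox{almost surely.}
\label{prop}
\end{equation}

\begin{lemma}\label{LemCont}
If $\mathcal S$ accumulates at $r_*$ from the left, then (\ref{prop}) holds.
\end{lemma}
\noindent
\textbf{Proof.} For $r<r_*$, let $V(r)=\int_r^{r_*}|\dot\sA^{12}|>0$ and $v_j=\sA^{jj}(r_*)-\sA^{jj}(r)$. Since $\dot\sA$ is positive semidefinite, $V(r)^2\leq v_1v_2$. The function $\partial_{12}\Phi$ vanishes at $r_*$. It solves the backward equation of $X$ with the source term
$$
\nu\Bigl((\dot\sA^{11}\partial_{11}\Phi+\dot\sA^{22}\partial_{22}\Phi)\,\partial_{12}\Phi+\dot\sA^{12}\bigl(\partial_{11}\Phi\,\partial_{22}\Phi+(\partial_{12}\Phi)^2\bigr)\Bigr).
$$
By Gronwall's inequality, $\|\partial_{12}\Phi(r,\cdot)\|_\infty\leq CV(r)$.

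Put $D_{jj'}=\e\phi_j''(X^j_{r_*})\phi_{j'}''(X^{j'}_{r_*})$ and $q_{12}=\sQ^{12}(r_*)$, and let $r\uparrow r_*$ within $\mathcal S$. For $r'<r''$ in $\mathcal S\cap[r,r_*]$, (\ref{self}) gives
$$
|\sA^{12}(r'')-\sA^{12}(r')|\leq\bigl(|\xi_{12}''(q_{12})|D_{12}+o(1)\bigr)\int_{r'}^{r''}|\dot\sA^{12}|+CV(r)(r''-r').
$$
Since $\sA^{12}$ is affine on the gaps, its total variation $V(r)$ is the supremum over partitions by points of $\mathcal S$. Summing over such partitions and dividing by $V(r)$, we get $|\xi''_{12}(q_{12})|D_{12}\geq1$.

For the diagonal entries, (\ref{self}) gives
$$
q_j-\sQ^{jj}(r)\geq(D_{jj}-o(1))v_j-CV(r)^2=(D_{jj}-o(1))v_j,
$$
while $0<v_j=(\xi_j''(q_j)+o(1))(q_j-\sQ^{jj}(r))$. Hence $\xi_j''(q_j)D_{jj}\leq1$. Since $q_{12}^2\leq q_1q_2$, we have $\xi_{12}''(q_{12})^2\leq\xi_1''(q_1)\xi_2''(q_2)$. Together these inequalities give $D_{12}^2\geq D_{11}D_{22}$, and (\ref{prop}) is the case of equality in the Cauchy--Schwarz inequality.
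\qed

\begin{lemma}\label{LemJump}
If $r_*$ is the right endpoint of a gap $(r_-,r_*)$ of $\mathcal S$, then (\ref{prop}) holds.
\end{lemma}
\noindent
\textbf{Proof.} We have $r_-=r(\zeta-)$ and $r_*=r(\zeta)$ for some $\zeta\in(0,\zeta_*]$, and $\nu=\zeta$ on the gap. Write
$$
\sA(r_*)-\sA(r_-)=\begin{pmatrix}v_1&v\\v&v_2\end{pmatrix},\qquad0<v^2\leq v_1v_2 .
$$
We will prove that $v^2=v_1v_2$ by comparing two descriptions of the tail of $M^1_{r_*}$.

\emph{Step 1: a change of variables.} Define the odd increasing diffeomorphism $\pi$ of $\Reals$ by $\Phi_1'(q_1,\pi(y))=\phi_1'(y)$. If $T_1=1$, the expansion in Lemma \ref{LemPDE}(i), applied to $\gamma_1$ and to $\tilde\gamma_1$, gives a constant $y_0$ such that
\begin{equation}
\pi(y)=y+y_0+O(e^{-2y}),\qquad\pi'(y)=1+O(e^{-2y}),\qquad y\to\infty .
\label{pi}
\end{equation}

If $T_1=0$, we claim that $\pi(y)=y$, and we set $y_0=0$. By Proposition \ref{PropLim}(a) there is $\zeta'$ such that $b=Q^{11}(\zeta')\in(q_1,1)$. Define $\pi_b$ at time $b$ in the same way as $\pi$. Lemma \ref{LemPDE}(i) gives $\pi_b(y)\sim y$. After $r_*$, the coordinate $X^1$ is the one-dimensional diffusion with parameter $\tilde\gamma_1$. Let $\tilde p$ be its transition density from $q_1$ to $b$, and let $p$ be the one for $\gamma_1$. Proposition \ref{PropLim}(b) says that
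$$
\tilde p(x,y)=p(\pi(x),\pi_b(y))\,\pi_b'(y).
$$
This holds for all $x$ and $y$, since $X^1_{r_*}$ has a positive density and both sides are continuous. Divide by the same identity at $x=0$ and use Lemma \ref{LemPDE}(ii). For fixed $x$ we get $xy=\pi(x)\pi_b(y)+O(1)$ as $y\to\infty$, which proves the claim.

\emph{Step 2: the tails.} Condition on a typical value $x$ of $X_{r_-}$. The increment of $X$ over the gap is a Gaussian vector tilted by $\exp\zeta(\phi_1+\phi_2)$. Hence, up to a constant, the logarithm of the density of $X^1_{r_*}$ is
\begin{equation}
-\frac{(y-x_1)^2}{2v_1}+\zeta\phi_1(y)+g(y),\qquad
g(y)=\log\e\exp\zeta\phi_2\Bigl(x_2+\frac v{v_1}(y-x_1)+z\Bigr),
\label{dens1}
\end{equation}
where $z$ is centered Gaussian with variance $v_2-v^2/v_1$. By Proposition \ref{PropLim}(b) and Lemma \ref{LemPDE}(ii), for some $x'\in\Reals$ this logarithm also equals
\begin{equation}
-\frac{(\pi(y)-x')^2}{2v_1}+\gamma_1(q_1)\Phi_1(q_1,\pi(y))+\chi(x',\pi(y))+\log\pi'(y).
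\label{dens2}
\end{equation}

Write $\phi_j(y)=y+\mathrm{const}+\hat\phi_j(y)$, where $\hat\phi_j(y)=\int_y^\infty(1-\phi_j')$. The function $\hat\phi_j$ is convex, and $-\log\hat\phi_j\sim\omega_j$ at $+\infty$. The function $\Phi_1(q_1,\cdot)$ has a decomposition of the same kind, with the same $\omega_1$. Let $\lambda_j=|v|/v_j$. Using the evenness of $\phi_2$ and shifting the Gaussian variable, we find a constant $x''$ such that $g$ is an affine function plus
$$
\hat g(y)=\log\e\exp\zeta\hat\phi_2(\lambda_1y+x''+z)\geq\zeta\hat\phi_2(\lambda_1y+x'').
$$
The inequality is Jensen's, and $\hat g(y)\to0$ as $y\to\infty$.

Now equate (\ref{dens1}) and (\ref{dens2}). By Step 1 and the Lipschitz property of $\chi$,
$$
\hat g(y)=\chi(x',y+y_0)+(\mbox{an affine function of }y)+O\bigl(e^{-(1-o(1))\omega_1(y)}\bigr).
$$
The sum of the first two terms on the right is concave and tends to zero at $+\infty$, so it is nonpositive. Comparing with the lower bound on $\hat g$, we get $\omega_2(\lambda_1y)\geq(1-o(1))\omega_1(y)$. Exchanging the systems gives $\omega_1(\lambda_2y)\geq(1-o(1))\omega_2(y)$. Therefore $\omega_1(\lambda_1\lambda_2y)\geq(1-o(1))\omega_1(y)$, so $\lambda_1\lambda_2\geq1$. This means that $v^2=v_1v_2$.

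\emph{Step 3.} By (\ref{self}), $\sA(r_*)-\sA(r_-)$ is the entrywise product of $\sQ(r_*)-\sQ(r_-)$ with a positive semidefinite matrix, namely the average of $(\xi''_{jj'}(Q^{jj'}))$ over the segment from $\sQ(r_-)$ to $\sQ(r_*)$. So $v^2=v_1v_2>0$ forces $\sQ(r_*)-\sQ(r_-)$ to be singular, with positive diagonal. This is the covariance matrix of $M_{r_*}-M_{r_-}$, whose two coordinates are therefore proportional, with a deterministic nonzero ratio. Given $X_{r_-}=x$, we have $X_{r_*}=x+(1,v/v_1)t$, where $t$ has a positive density on $\Reals$. Differentiating the proportionality in $t$ gives (\ref{prop}).
\qed

\begin{lemma}\label{LemEquiv}
If (\ref{prop}) holds, then the systems are equivalent.
\end{lemma}
\noindent
\textbf{Proof.} By Girsanov's theorem, the law of $X_{r_*}-h$ given $h$ is equivalent to $N(0,\sA(r_*))$. If $\sA(r_*)$ were invertible, (\ref{prop}) would make $\phi_1''$ constant, which is impossible. Its diagonal is positive, so its range is spanned by $(1,\varsigma\kappa)$ for some $\kappa>0$ and $\varsigma=\pm1$. By (\ref{prop}), for almost every $h$ the functions
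$$
z\mapsto\phi_1'(h^1+z)\quad\mbox{and}\quad z\mapsto\phi_2'(\varsigma h^2+\kappa z)
$$
have proportional derivatives. Both increase from $-1$ to $1$, so they coincide. Comparing their zeros gives $\varsigma h^2=\kappa h^1$, and then $\phi_1'(y)=\phi_2'(\kappa y)$. Hence $\omega_1(y)\sim\omega_2(\kappa y)$, which shows that $T_1=T_2$, and that $\kappa=1$ if $T_1=1$.

We also get $M^2_{r_*}=\varsigma M^1_{r_*}$, so $q_1=q_2=\varsigma\sQ^{12}(r_*)=q>0$. The vector $(\kappa,-\varsigma)$ lies in the kernel of $\sA(r_*)=\Xi'(\sQ(r_*))$, that is,
$$
\sum_{p\geq2}pq^{p-1}\,\e\bigl(\kappa\beta^1_pg^1_{1,\ldots,1}-\varsigma^p\beta^2_pg^2_{1,\ldots,1}\bigr)^2=0 .
$$
This proves (\ref{equiv}).
\qed

\begin{proposition}\label{PropKey}
Suppose that the systems are not equivalent. Along any admissible sequence, $\liminf(F_{N+1}-F_N)\geq P_1+P_2$. If $F_{N+1}-F_N\to P_1+P_2$, then $\e U\to u_*$.
\end{proposition}
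\noindent
\textbf{Proof.} Consider a subsequential limit. By Lemmas \ref{LemCont}--\ref{LemEquiv}, $\sA^{12}$ is constant after $r(0)$, so (\ref{split}) holds for $r\geq r(0)$. By (\ref{self}), $\sQ^{12}$ is constant on $[r(0),r(\zeta_*)]$, and hence $Q^{12}\equiv u$. Since $\nu=0$ before $r(0)$, the limit in Proposition \ref{PropLim}(c) is $\PP_1(\tilde\gamma_1)+\PP_2(\tilde\gamma_2)\geq P_1+P_2$. In the case of equality, uniqueness gives $\tilde\gamma_j=\gamma_j$, so $Q^{jj}(0)=c_j$ and $|u|\leq\sqrt{c_1c_2}$. The identity $u=\e M^1_{r(0)}M^2_{r(0)}$ then reads $u=\varphi(u)$, and $u=u_*$.
\qed

\section{Proof of the main results.}

\noindent
\textbf{Proof of Theorem \ref{Main}.} Let $P=P_1+P_2$. For $0<\eps\leq1-u_*$, define
$$
\mathcal C_N=\frac1N\,\LL^{T_1}_\sigma\,\LL^{T_2}_{\{\rho:\,R(\sigma,\rho)\geq u_*+\eps\}}\bigl(H^1(\sigma)+H^2(\rho)\bigr).
$$
It is enough to prove that
\begin{equation}
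\limsup_{N\to\infty}\e\,\mathcal C_N<P .
\label{gap}
\end{equation}
Indeed, (\ref{Parisi}) and Gaussian concentration then give $\eta,K>0$ such that $N\mathcal C_N\leq\LL^{T_1}H^1+\LL^{T_2}H^2-3\eta N$ with probability at least $1-Ke^{-N/K}$. This implies (a), (b) and (c) for deviations above $u_*$. Replacing $H^2(\rho)$ by $H^2(-\rho)$ changes $u_*$ to $-u_*$ and gives the deviations below. So suppose that (\ref{gap}) fails.

\emph{Step 1: choice of the parameters.} Let $\delta=\eps/8$. Choose $\zeta_*$ and $w_*=(\varkappa,1/\varkappa)$ so that
\begin{equation}
\sum_jw_{*,j}^2\min\bigl(C_0,\,1/T_j-\zeta_*\bigr)\leq\delta\zeta_* .
\label{choice}
\end{equation}
If $T_1=0$, take $\varkappa=1$ and $\zeta_*$ large. If $T_1=1$, take $\varkappa$ large and then $\zeta_*$ close to $1$. By Lemma \ref{LemPDE}(iii), there are integers $\zeta_*<\bar\zeta_1<\bar\zeta_2<\cdots$ such that, for $T_j=0$, the points $q_{i,j}=\inf\{q:\gamma_j(q)\geq\bar\zeta_i\}$ are less than $1$ and
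\begin{equation}
\sum_{j:\,T_j=0}\ \sum_{i\geq1}4^i\,\e\Phi_j''(q_{i,j},X_{q_{i,j}})\leq\delta\zeta_* .
\label{probes}
\end{equation}
Here $X$ is the one-dimensional diffusion of $\gamma_j$.

For each $n$ we will choose, in this order, a small $\lambda>0$, a large $B>\bar\zeta_n$ (or $B=1$ if $T_2=1$), a large $k$ and a large $N$. Let the $\tau_{l,w}$ be independent and uniform on intervals with left endpoint $k^{-4}$ and the following lengths:
\begin{itemize}
\item $\lambda$ for the \emph{coupling} $\tau_*=\tau_{L,w_*}$;
\item $4^i\lambda$ for the \emph{probes}, which have $\zeta_l=\bar\zeta_i$ with $i\leq n$, and $w=e_j$ with $T_j=0$;
\item $k^{-4}$ for all the others.
\end{itemize}
With this order of choices, (A1) holds for all $\tau$ in the box. By Lemmas \ref{LemConc} and \ref{LemCav}, we can also ensure that, for all large $N$,
\begin{equation}
\p_\tau\bigl(B^d\epsilon_d\leq1/n\mbox{ for all }d\leq n\bigr)\geq1-1/n .
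\label{good}
\end{equation}
Below, $o(\lambda)$ denotes an error that these choices make at most $\lambda/n$, and the constants $C$ do not depend on $n$.

\emph{Step 2: bounds on the free energy.} Define
$$
\mathcal E_N(\tau)=\frac{F_N}N-P-\frac12\sum_{l,w}\tau_{l,w}\zeta_l|w|^2 .
$$
By (\ref{deriv}), all partial derivatives of $\mathcal E_N$ are $O(B)$, so changing every variance by $O(k^{-4})$ changes it by $o(\lambda)$. Its derivative in a probe is $\frac12\int_{\bar\zeta_i}^\infty(1-Q^{jj})\geq0$. By (\ref{deriv}), (\ref{apriori}) and (\ref{choice}), in the box we have
\begin{equation}
\zeta_*\e U\leq\frac{\partial\mathcal E_N}{\partial\tau_*}\leq\zeta_*(\e U+\delta).
\label{dtilt}
\end{equation}
Also $\mathcal E_N(0)=o(\lambda)$, by (\ref{Parisi}) and because passing from a maximum to inverse temperature $B$ costs at most $B^{-1}\log2$ per site.

If only the probes are nonzero, $F_N$ is a sum over the two systems. For a system with $T_j=0$, run the interpolation of Lemma \ref{LemBand} with $m=0$, $a=0$, $b=1$, $\delta=0$ and $\beta=B$. Use a cascade whose parameters include the numbers $\bar\zeta_i/B$, and keep the probe fields on these levels throughout. Up to an error $C\int(\gamma_j-B)_++o_N(1)$, the resulting upper bound is $\PP_j(\gamma_j)$ with an additional Cole--Hopf step inserted at each $q_{i,j}$. This step has parameter $\bar\zeta_i$ and the variance of the corresponding probe. Since $q_{i,j}<1$, the bound is smooth in these variances, and its partial derivatives at zero are
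$$
\frac12\e\bigl(\Phi_j''+\bar\zeta_i(\Phi_j')^2\bigr)(q_{i,j},X_{q_{i,j}})\leq\frac12\Bigl(\e\Phi_j''(q_{i,j},X_{q_{i,j}})+\bar\zeta_i\Bigr).
$$
By (\ref{probes}), it follows that
\begin{equation}
-o(\lambda)\leq\mathcal E_N(\tau)\leq\delta\zeta_*\lambda+o(\lambda)\quad\mbox{when }\tau_*=k^{-4}.
\label{notilt}
\end{equation}
Together with (\ref{dtilt}), this gives $|\mathcal E_N|\leq C_1\lambda$ on the whole box for all large $N$. Integrating the derivative in a probe over its interval, we get $\e_\tau\int_{\bar\zeta_i}^\infty(1-Q^{jj})\leq C4^{-i}$. Therefore
\begin{equation}
\e_\tau\Upsilon\leq C,\quad\mbox{where}\quad\Upsilon=\sum_{j:\,T_j=0}\ \sum_{i\leq n}2^i\int_{\bar\zeta_i}^\infty(1-Q^{jj}(\zeta))\,d\zeta .
\label{tight}
\end{equation}

Now we use the failure of (\ref{gap}). Turning off the probes does not increase $\mathcal E_N$. When only $\tau_*$ is nonzero, $e^{\Psi_0}$ is an iterated $L^{\zeta_*}$, $L^{B_1}$, $L^{B_2}$ norm of $e^{\HH}$ in the variables $z_{L,w_*},\sigma,\rho$. Since $\zeta_*\leq B_1\leq B_2$, Minkowski's inequality shows that taking the norm in $z_{L,w_*}$ innermost can only decrease it. That integration replaces the Gaussian term by $\frac12N\zeta_*\tau_*(|w_*|^2+2R(\sigma,\rho))$. Restricting to $R(\sigma,\rho)\geq u_*+\eps$, we obtain
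$$
\mathcal E_N(\tau)\geq\e\,\mathcal C_N-P+\zeta_*\tau_*(u_*+\eps)-o(\lambda).
$$
Thus there are arbitrarily large $N$ for which
\begin{equation}
\e_\tau\mathcal E_N\geq\tfrac12\zeta_*\lambda(u_*+\eps)-o(\lambda).
\label{lower}
\end{equation}

\emph{Step 3: choice of $N$.} Let $a_N=N\e_\tau\mathcal E_N$, so that $a_N\leq C_1\lambda N$ for large $N$. Start from a large $N$ that satisfies (\ref{lower}), and increase it by one as long as $a_{N+1}-a_N>2C_1\lambda$. This procedure stops, and $a_N/N$ increases during it. The final $N$ therefore satisfies (\ref{lower}) and $a_{N+1}-a_N\leq2C_1\lambda$. With this choice, (A1) gives
\begin{equation}
\limsup_{n\to\infty}\e_\tau(F_{N+1}-F_N)\leq P .
\label{incr}
\end{equation}
Integrating (\ref{dtilt}) in $\tau_*$ and using (\ref{notilt}), we also have
$$
\e_\tau\mathcal E_N\leq\zeta_*\lambda\Bigl(\frac{u_*}2+2\delta+\e_\tau|\e U-u_*|\Bigr)+o(\lambda).
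$$
Comparison with (\ref{lower}) yields
\begin{equation}
\liminf_{n\to\infty}\e_\tau|\e U-u_*|\geq\eps/4 .
\label{far}
\end{equation}

\emph{Step 4: the contradiction.} For $t>0$, let $\Omega_{n,t}$ be the set of $\tau$ for which $\Upsilon\leq t$ and the event in (\ref{good}) holds. By (\ref{tight}), its probability is at least $1-C/t-1/n$. For fixed $t$, every sequence of points $\tau\in\Omega_{n,t}$ is admissible, because the bound on $\Upsilon$ gives (A3). By Proposition \ref{PropKey},
$$
\liminf_{n\to\infty}\inf_{\Omega_{n,t}}(F_{N+1}-F_N)\geq P .
$$
Since $F_{N+1}-F_N\geq-C$ everywhere and $t$ is arbitrary, (\ref{incr}) implies that $F_{N+1}-F_N\to P$ in $\p_\tau$-probability. By (\ref{far}), the event $|\e U-u_*|\geq\eps/8$ has $\p_\tau$-probability bounded away from zero. For large $t$ we can therefore choose points of $\Omega_{n,t}$ along which $F_{N+1}-F_N\to P$ and $|\e U-u_*|\geq\eps/8$. This contradicts Proposition \ref{PropKey} and proves (\ref{gap}).
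\qed

\medskip\noindent
\textbf{Proof of Theorem \ref{Converse}.} After a spin flip and a rescaling, we may assume that $H^1=H^2=H$. Write $c=c_1=c_2$, and suppose that the conclusion of Theorem \ref{Main} holds with a constant $u$. Fix $\eps>0$. Let $H_t$ be obtained from $H$ by replacing each coupling $g$ with $tg+\sqrt{1-t^2}\,g'$, where $g'$ is an independent copy and $0<t<1$. With probability tending to one, $\max|H_t-H|\leq CN\sqrt{1-t}$.

Take $t$ close to $1$. At zero temperature, the ground state of $H_t$ then lies in $\mathcal G^1_\eta$. At positive temperature, its Gibbs measure is at most $e^{N/(2K)}G^1$. In both cases the overlap between the systems $H$ and $H_t$ is within $\eps$ of $u$ with probability tending to one. These systems are not equivalent, so by Theorem \ref{Main} this overlap converges to a point of $[-c,c]$. Since $\eps$ is arbitrary, $|u|\leq c$.

At zero temperature, the choice $\sigma=\rho$ forces $u=1$, whereas $c<1$ by Lemma \ref{LemFix}. At positive temperature, let $\mu$ be the Parisi measure and take $p\geq2$ with $\beta_p\neq0$. The $p$th moment of the overlap of two Gibbs samples converges to $\int q^p\,d\mu$, see \cite{Pan08}. Hence $\int q^p\,d\mu=u^p\leq c^p$, and $\mu$ is the point mass at $c$, contrary to the assumption.
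\qed

\end{document}
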